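\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zt}{\mathbb{Z}_{(2)}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\eps}{\varepsilon}

\title{The sphere of origin of the Kervaire invariant element $\theta_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Spaces and spectra are localized at $2$ unless we say otherwise. We write $\A$ for the mod $2$ Steenrod algebra and $\Ext_\A^{s,t}(X)$ for the $E_2$ term of the Adams spectral sequence for $\pi_*^S(X)$, omitting $X$ when it is the sphere. Let $P$ be the suspension spectrum of $\R P^\infty$, with skeleta $P^l$, and put $P_k=P/P^{k-1}$ and $P_k^l=P^l/P^{k-1}$. The names of elements in low stems, and the relations among them, are those of Toda \cite{Toda}.

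An element $\alpha\in\pi_N^S$ \emph{desuspends to $S^l$} if it comes from $\pi_{N+l}(S^l)$. The lowest such sphere is its \emph{sphere of origin}.

By Browder's theorem \cite{Browder}, the elements of Kervaire invariant one are those detected by the classes $h_j^2$. Any such element of $\pi^S_{2^{j+1}-2}$ is called a $\theta_j$. They exist for $j\le5$ (\cite{MT,BJM84}) and do not exist for $j\ge7$ (\cite{HHR}). Lin, Wang and Xu have proved that $\theta_6$ exists \cite{LWX}.

Mahowald's conjectural picture of the EHP sequence predicts where these elements originate (\cite{Ma67,Ma82}; see \cite[\S1.5]{Rav}). The Hopf invariant of $\theta_j$ should be the $j$th term of the sequence
\[
\eta,\quad \nu,\quad \sigma,\quad \eta\sigma,\quad \eta^2\sigma,\quad \zeta,\quad\dots
\]
of generators of the image of $J$. Here $\zeta$ generates $\pi_{11}^S=\Z/8$. For $j\le3$ this is the classical description of $\eta^2$, $\nu^2$ and $\sigma^2$, and $j=4$ is in the range where the EHP sequence has been computed. For general $j$, Mahowald \cite{Ma82} and Barratt, Jones and Mahowald \cite{BJM87} related the Kervaire invariant to the $J$-homology of $P$. This bounds the sphere of origin from below. It does not rule out an earlier obstruction to desuspension which $J$-homology fails to detect.

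The purpose of this paper is to prove the prediction for the last Kervaire invariant element.

\begin{thm}\label{thm:six}
Every $\alpha\in\pi_{126}^S$ desuspends to $S^{116}$, and $\alpha$ desuspends to $S^{115}$ if and only if its Kervaire invariant is zero. Every $\theta_6$ has a desuspension to $S^{116}$ with Hopf invariant $\zeta$.
\end{thm}

The same proof treats $\theta_5$.

\begin{thm}\label{thm:five}
Every $\alpha\in\pi_{62}^S$ desuspends to $S^{54}$, and $\alpha$ desuspends to $S^{53}$ if and only if its Kervaire invariant is zero. Every $\theta_5$ has a desuspension to $S^{54}$ with Hopf invariant $\eta^2\sigma$.
\end{thm}

The closest earlier calculation is that of Wu \cite{Wu}. For a $\theta_5$ of order two he determines the image in $\pi_{62}^S(P^{62}_{47})$ of a lift to $P^{62}$, and this comes near to Theorem \ref{thm:five} for that element. His argument compares twice the lift with the Whitehead square, so it uses $2\theta_5=0$. It is not known whether there is a $\theta_6$ of order two. We neither assume nor prove that there is.

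The Gottlieb group $G_{n+r}(S^n)$ is the kernel of the Whitehead product $[\iota_n,-]$ on $\pi_{n+r}(S^n)$. Golasi\'nski and Mukai \cite{GM} determined these groups for $r\le13$, apart from the $2$-components in the two cases $(r,n)=(9,53)$ and $(11,115)$. Our theorems settle both cases. The following statements are integral.

\begin{coro}\label{cor}
\begin{enumerate}
\item $[\iota_{115},\zeta]=0$, and $G_{126}(S^{115})=\pi_{126}(S^{115})=\Z/504$.
\item $[\iota_{53},\eta^2\sigma]=0$, and $G_{62}(S^{53})=\Z/2(\eta^2\sigma)\oplus\Z/2(\nu^3)$.
\item $\R^d$ contains a closed framed $126$-dimensional submanifold of Kervaire invariant one if and only if $d\ge242$.
\end{enumerate}
\end{coro}

We now describe the plan of the paper. From here on $j$ is $5$ or $6$, and
\[
m=2^j,\qquad N=2m-2,\qquad
(k,\beta)=\begin{cases}(53,\ \eta^2\sigma)&\text{if } j=5,\\ (115,\ \zeta)&\text{if } j=6.\end{cases}
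\]
For $f\in\pi_N^S(P)$, put $\eps(f)=1$ if $f$ has Adams filtration exactly one, and $\eps(f)=0$ otherwise. For an element of $\pi_N^S(P^N)$, define $\eps$ by passing to $P$. In Section \ref{se:JH} we deduce the following from standard facts about James--Hopf maps.

\begin{prop}\label{prop:JH}
There is a homomorphism $H:\pi_N^S\to\pi_N^S(P)$ with the following properties, where $H_l(\alpha)$ denotes the image of $H(\alpha)$ in $\pi_N^S(P_l)$.
\begin{enumerate}
\item For $l\ge k$, $\alpha$ desuspends to $S^l$ if and only if $H_l(\alpha)=0$.
\item If $H_k(\alpha)$ equals $\gamma\in\pi_{N-k}^S$ on the bottom cell of $P_k$, then $\alpha$ has a desuspension to $S^{k+1}$ with Hopf invariant $\gamma$.
\item The Kervaire invariant of $\alpha$ is $\eps(H(\alpha))$.
\end{enumerate}
\end{prop}

Our calculations take place in the complex
\[
Y=P^N_{N-13}.
\]
Since $N-7\equiv7\pmod 8$, the sphere $S^{N-7}$ has seven independent vector fields. So there is a stable map $\varphi:S^{N-7}\to P^{N-7}_{N-13}\subset Y$ of degree one on the $(N-7)$-cell (\cite{Ad62}). Let
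\[
g=\varphi\circ\sigma\in\pi_N^S(Y).
\]
The main work is the next theorem. It is proved in Section \ref{se:K}, using the $\Ext$ calculations of Section \ref{se:Ext}.

\begin{thm}\label{thm:image}
The element $g$ has order $16$. The image in $\pi_N^S(Y)$ of any $f\in\pi_N^S(P^N)$ is $cg$ for an integer $c\equiv 2^{j-3}\eps(f)\pmod{2^{j-2}}$.
\end{thm}

In Section \ref{se:last} we prove Corollary \ref{cor} and the following.

\begin{prop}\label{prop:cell}
In $\pi_N^S(P_k)$ the image of $2^{j-2}g$ is zero. The image of $2^{j-3}g$ is non-zero and equals $\beta$ on the bottom cell.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:six} and \ref{thm:five}]
Let $\alpha\in\pi_N^S$. For dimensional reasons $H(\alpha)$ lifts to $P^N$. The map $P^N\to P_k$ factors through $Y$. By Proposition \ref{prop:JH}~(3), Theorem \ref{thm:image} and Proposition \ref{prop:cell}, $H_k(\alpha)$ is zero if $\alpha$ has Kervaire invariant zero. If the Kervaire invariant is one, $H_k(\alpha)$ is the non-zero class given by $\beta$ on the bottom cell. In both cases $H_{k+1}(\alpha)=0$. Now apply Proposition \ref{prop:JH}~(1) and (2).
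\end{proof}

\section{Proof of Proposition \ref{prop:JH}}\label{se:JH}

We recall two properties of the second James--Hopf map $QS^0\to Q(\R P^\infty_+)$. Split $\R P^\infty_+$ stably as $P\vee S^0$, and let $H$ and $H'$ be the two components of the induced map on $\pi_N$.

First, the component $QS^0\to QP$ is the limit of maps $\Omega^lS^l\to QP^{l-1}$ which fit into maps of fibration sequences
\begin{equation}\label{eq:EHP}
\begin{array}{ccccc}
\Omega^lS^l&\longrightarrow&\Omega^{l+1}S^{l+1}&\longrightarrow&\Omega^{l+1}S^{2l+1}\\
\downarrow&&\downarrow&&\downarrow\\
QP^{l-1}&\longrightarrow&QP^l&\longrightarrow&QS^l.
\end{array}
\end{equation}
The top row is the EHP fibration and the right vertical map is stabilization (\cite{Ku82}; see \cite[\S1.5]{Rav}). The suspension theorem and the five lemma then give the usual metastable isomorphism
\begin{equation}\label{eq:meta}
\pi_n(QS^0,\Omega^lS^l)\cong\pi_n^S(P_l),\qquad n\le3l-3.
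\end{equation}

Second, the James--Hopf map followed by the transfer $Q(\R P^\infty_+)\to QS^0$ is the map $x\mapsto x^2-x$ (\cite{Segal,Ku87}). On $P\vee S^0$ the transfer is $(t,2)$, where $t:P\to S^0$ is the Kahn--Priddy map \cite{KP}. Squaring induces zero on $\pi_N(Q_0S^0)$, because the diagonal $S^N\to S^N\wedge S^N$ is null. Hence
\begin{equation}\label{eq:KP}
t_\#H(\alpha)+2H'(\alpha)=-\alpha .
\end{equation}

The isomorphism \eqref{eq:meta} applies for $n\le N+1$ and $l\ge k$. So (1) follows from the exact sequence of the pair $(QS^0,\Omega^lS^l)$.

Under the hypothesis of (2) we have $H_{k+1}(\alpha)=0$, so $\alpha$ has a desuspension $\alpha'$ to $S^{k+1}$. Let $\gamma'$ be its Hopf invariant. By \eqref{eq:EHP}, $\gamma$ and $\gamma'$ have the same image in $\pi_N^S(P_k)$. Thus $\gamma-\gamma'$ is the boundary of an element of
\[
\pi_{N+1}^S(P_{k+1})\cong\pi_{N+1}(QS^0,\Omega^{k+1}S^{k+1}).
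\]
The boundary of this element in $\pi_N(\Omega^{k+1}S^{k+1})$ is stably trivial and has Hopf invariant $\gamma-\gamma'$. Adding it to $\alpha'$ proves (2).

For (3), let $e_i$ generate $H_i(P;\Z/2)$, and let $\widehat h_i\in\Ext_\A^{0,2^i-1}(P)$ be the class of $e_{2^i-1}$. The map $t$ raises Adams filtration, and it induces $t_*:\Ext_\A^{s,r}(P)\to\Ext_\A^{s+1,r+1}$. It is known (\cite{Lin,CLM}) that
\begin{equation}\label{eq:Ext1}
\Ext_\A^{0,N}(P)=0,\qquad \Ext_\A^{1,N+1}(P)=\Z/2(\widehat h_jh_j),\qquad t_*(\widehat h_jh_j)=h_j^2 .
\end{equation}
So $t_\#f$ is detected by $h_j^2$ if $\eps(f)=1$, and it has filtration at least $3$ if $\eps(f)=0$. By Browder's theorem the Kervaire invariant of $t_\#f$ is $\eps(f)$. The Kervaire invariant is a homomorphism to $\Z/2$, so (3) follows from \eqref{eq:KP}. This proves Proposition \ref{prop:JH}.

\section{Calculations of some $\Ext$ groups}\label{se:Ext}

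Put $b=N-14$, which is divisible by $16$. The complex $M=P^b_{b-1}$ is a mod $2$ Moore spectrum. Consider the cofibration
\[
M\longrightarrow P^N_{b-1}\longrightarrow Y\xrightarrow{\ \partial\ }\Sigma M,
\]
which for $N=62$ is the one used in \cite[\S4]{Wu}. Let
\[
L=\ker\bigl(\partial_\#:\pi_N^S(Y)\to\pi_{N-1}^S(M)\bigr).
\]
The image of $\pi_N^S(P^N)$ in $\pi_N^S(Y)$ is contained in $L$. In this section we prove the following bound.

\begin{prop}\label{prop:L}
$L$ has at most $8$ elements, and it contains $2\pi_N^S(Y)$.
\end{prop}

For $i<16$ we have $\binom{b+a}{i}\equiv\binom ai\pmod2$. So $H^*(Y)\cong\Sigma^bH^*(P^{14})$ as $\A$-modules. The groups $\Ext_\A^{s,s+14}(P^{14})\cong\Ext_\A^{s,s+14}(P)$ are known (\cite{Wh}; both are displayed in \cite[\S4]{Wu}). From them we find that $\Ext_\A^{s,s+N}(Y)$ is $\Z/2$ for $1\le s\le5$ and is zero for all other $s$. The generators are as follows.
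\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
s&1&2&3&4&5\\ \hline
\text{generator}&\rule{0pt}{2.8ex}\widehat h_3h_3&\widehat h_3h_0h_3&\widehat d_0&\widehat d_0h_0&\widehat d_0h_0^2
\end{array}
\end{equation}
By the algebraic Kahn--Priddy theorem \cite{Lin}, $t_*$ is onto in positive stems. Thus the classes of $\Ext_\A(P)$ with these names satisfy $t_*(\widehat h_3h_3)=h_3^2$ and $t_*(\widehat d_0)=d_0$.

The map $\partial$ is zero in mod $2$ cohomology. So it induces a map of Adams spectral sequences which raises filtration by one. On $E_2$ this map is the connecting homomorphism $\delta:\Ext_\A^{s,r}(Y)\to\Ext_\A^{s+1,r}(M)$.

\begin{lemm}\label{lem:delta}
$\delta(\widehat h_3h_3)=e_{b-1}h_3^2$ and $\delta(\widehat d_0)=e_{b-1}d_0$.
\end{lemm}

\begin{proof}
We use the lambda algebra $\Lambda$. The $\Ext$ groups of a stunted projective space $X$ are the homology of $H_*(X)\otimes\Lambda$ with differential
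\[
d(e_c\lambda_I)=e_c\,d(\lambda_I)+\sum_{i\ge0}\binom{c-i-1}{i+1}e_{c-i-1}\lambda_i\lambda_I ,
\]
and $t_*$ is induced by $e_a\lambda_I\mapsto\lambda_a\lambda_I$ (\cite{Lin,CLM}). Take $c=b+a$ with $1\le a\le14$. The terms of the sum that belong to $H_*(M)\otimes\Lambda$ are
\[
\binom{b}{a}e_b\lambda_{a-1}\lambda_I+\binom{b-1}{a+1}e_{b-1}\lambda_a\lambda_I=e_{b-1}\lambda_a\lambda_I ,
\]
because $16$ divides $b$. So $\delta$ is $t_*$ followed by the inclusion of the bottom cell of $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L}]
Since $\pi_{13}^S=0$ and $\pi_{14}^S=(\Z/2)^2$, we have $\pi_{N-1}^S(M)=(\Z/2)^2$. This shows that $2\pi_N^S(Y)\subset L$.

The $E_2$ term for the sphere is zero in stem $13$. In stem $14$ it has basis $h_3^2$, $h_0h_3^2$, $d_0$, $h_0d_0$, $h_0^2d_0$. Hence the $E_2$ term for $M$ in stem $N-1$ has basis $e_{b-1}h_3^2$, $e_{b-1}d_0$. As $\pi_{N-1}^S(M)$ has order $4$, both classes are non-zero in $E_\infty$. By Lemma \ref{lem:delta}, no element of $L$ is detected by $\widehat h_3h_3$ or by $\widehat d_0$. Three of the classes in \eqref{eq:table} remain, so $L$ has order at most $8$.
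\end{proof}

\section{Proof of Theorem \ref{thm:image}}\label{se:K}

We shall identify the elements of $L$ by a complex $e$-invariant. Let $K$ be complex $K$-theory with Bott class $u$. For an odd integer $q$, let $\psi^q$ be the Adams operation with $\psi^qu=qu$. We use the standard description
\begin{equation}\label{eq:KofP}
K_{N+1}(P)=\Q/\Zt,\qquad K_{N+1}(P^{2r})=2^{-r}\Zt/\Zt,\qquad K_N(P^{2r})=0 .
\end{equation}
The operation $\psi^q$ is the identity on $K_{-1}(P)$, so it multiplies $K_{N+1}(P)$ by $q^m$. Note that $5^m-1$ is an odd multiple of $2^{j+2}$.

From \eqref{eq:KofP} we get $K_N(Y)=0$ and
\[
K_{N+1}(Y)=2^{1-m}\Zt/2^{8-m}\Zt\cong\Z/128 .
\]
Since $j\ge5$, $\psi^5$ is the identity on this group. Given $y\in\pi_N^S(Y)$, choose $z\in K_{N+1}(Y\cup_ye^{N+1})$ of degree one on the top cell, and put
\[
e(y)=\psi^5z-z\in K_{N+1}(Y).
\]
This is independent of $z$, and $e$ is a homomorphism.

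\begin{lemm}\label{lem:g}
$e(g)$ is an odd multiple of $2^{4-m}$. The element $g$ has order $16$, and $L=\Z/8(2g)$.
\end{lemm}

\begin{proof}
The map $\varphi$ factors through $P^{N-6}_{N-13}$ and has degree one on the $(N-7)$-cell. So it sends a generator of $K_{N+1}(S^{N-7})$ to a generator of the cyclic group
\[
K_{N+1}(P^{N-6}_{N-13})=2^{4-m}\Zt/2^{8-m}\Zt .
\]
The complex $e$-invariant of $\sigma$ is an odd multiple of $1/16$ (\cite{Ad66}), and $5^4-1=16\cdot39$. So in the mapping cone of $\sigma$, the operation $\psi^5-1$ sends the top class to an odd multiple of $u^4$ times the bottom class. The first statement follows by naturality.

In particular $e(g)$ has order $16$, so $2g$ has order at least $8$. The remaining statements now follow from Proposition \ref{prop:L}.
\end{proof}

The next proposition is a $K$-theoretic form of the connection between the Kervaire invariant and $J$-homology found in \cite{Ma82,BJM87}. We prove it directly in the form that we need.

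\begin{prop}\label{prop:e}
Let $f\in\pi_N^S(P^N)$, and let $y$ be its image in $\pi_N^S(Y)$. Then
\[
e(y)\equiv \eps(f)\,2^{j+1-m}\pmod{2^{j+2-m}\Zt}.
\]
\end{prop}

Granting this, Theorem \ref{thm:image} follows. Indeed $y\in L$, so $y=cg$ for some integer $c$ by Lemma \ref{lem:g}. Since $j+2\le8$, we may compare $e(y)=c\,e(g)$ with the proposition modulo $2^{j+2-m}$. This gives $c\equiv2^{j-3}\eps(f)\pmod{2^{j-2}}$.

To prove Proposition \ref{prop:e} we express the Adams operations in terms of the $BP_*BP$-coaction. Let $T:BP\to MU\to K$ be the Todd orientation. The ring maps $\psi^qT$ and $T$ together define a ring map $BP\wedge BP\to K$. We write the image of $c\in BP_{2n}BP$ under this map as $c(q)u^n$. Let $I\subset BP_*BP$ be the ideal $(2,v_1,v_2,\dots)$.

\begin{lemm}\label{lem:poly}
For $c\in BP_{2n}BP$, the function $2^nc(q)$ is a polynomial in $\Zt[q]$. This polynomial is zero mod $2$ if $c\in I$. It is congruent to $(q-1)^n$ mod $2$ if $c=t_1^n$.
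\end{lemm}

\begin{proof}
Let $\ell_i$ and $\ell_i'$ be the left and right copies of the coefficients of the logarithm. They have degree $2(2^i-1)$, and $BP_*BP\subset\Zt[\ell_i,\ell_i']$. We have $T(\ell_i)=\pm u^{2^i-1}/2^i$. Since $2^i-1\ge i$, the rule $c\mapsto2^nc(q)$ is a ring homomorphism into $\Zt[q]$.

This homomorphism sends $v_i$ to an integral multiple of $(2q)^{2^i-1}$. So it is zero mod $2$ on $I$. It sends $t_1=\ell_1'-\ell_1$ to $\pm(q-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:e}]
Put $\eps=\eps(f)$, $d=m/2$ and $C=P\cup_fe^{N+1}$. Recall that $BP_*(P)$ is generated over $BP_*$ by classes $b_r\in BP_{2r-1}(P)$ which come from $P^{2r-1}$ and reduce to $e_{2r-1}$. In the notation of \eqref{eq:KofP} we have $u^{m-r}T(b_r)=a_r/2^r$ with $a_r$ odd.

Since $BP_N(P^N)=0$, there is a class $z_0\in BP_{N+1}(P^N\cup_fe^{N+1})$ of degree one on the top cell. Its image in $H_*(C;\Z/2)$ has a reduced coaction, and this is a cobar cocycle representing the class of $f$ in $\Ext_\A^{1,N+1}(P)$. By \eqref{eq:Ext1} the cocycle is cohomologous to $\eps\,\xi_1^m\otimes e_{m-1}$. The only coboundary available is that of $e_{2m-1}$. So for one of the two classes $z=z_0$, $z=z_0+b_m$ in $BP_{N+1}(C)$, the reduced mod $2$ coaction is exactly $\eps\,\xi_1^m\otimes e_{m-1}$. We fix this $z$.

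The Thom reduction $BP_*BP\to\A_*$ has kernel $I$ and sends $t_1$ to $\xi_1^2$. Therefore the coaction on $z$ has the form
\[
1\otimes z+\sum_{r=1}^mc_r\otimes b_r,\qquad c_r\in BP_{2(m-r)}BP,
\]
where $c_d\equiv\eps t_1^d$ mod $I$, and $c_r\in I$ for $r\ne d$. Define
\[
F(q)=\psi^qT(z)-T(z)\in K_{N+1}(P)=\Q/\Zt .
\]
Then $F(q)=\sum_ra_rc_r(q)/2^r$. By Lemma \ref{lem:poly} we can write this as
\begin{equation}\label{eq:F1}
F(q)=2^{-m}\sum_{i\ge0}A_i(q-1)^i,\qquad A_i\in\Zt,\qquad A_d\equiv\eps\pmod2,
\end{equation}
where the sum is finite. In particular $F(q)$ depends only on $q$ mod $2^m$.

There is a second expression for $F$. From $\psi^{qq'}=\psi^q\psi^{q'}$ we obtain the cocycle identity
\[
F(qq')=q^mF(q')+F(q).
\]
Choose $\tau\in\Q/\Zt$ with $F(5)=(5^m-1)\tau$, and put $G(q)=F(q)-(q^m-1)\tau$. Then $G$ satisfies the same identity and $G(5)=0$, so $G(5q)=G(q)$. Now $G$ depends only on $q$ modulo a power of $2$, and the powers of $5$ are $2$-adically dense in $1+4\Z$. So $G(q)$ depends only on $q$ mod $4$. Since $m$ is even, the identity also gives $2G(-1)=G(1)=0$. Thus
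\begin{equation}\label{eq:F2}
F(1+2s)=\bigl((1+2s)^m-1\bigr)\tau+s\,G(-1)\qquad\text{for all } s\in\Z.
\end{equation}

We compare \eqref{eq:F1} and \eqref{eq:F2} by taking a $d$th difference. For a function $E$ of odd integers, let
\[
D(E)=\sum_{s=0}^d(-1)^{d-s}\binom ds E(1+2s).
\]
Then $D\bigl((q-1)^i\bigr)=2^i\,d!\,S(i,d)$. Here the Stirling number $S(i,d)$ is an integer, equal to $0$ for $i<d$ and to $1$ for $i=d$. Because $d$ is a power of $2$, the number $2^dd!$ is an odd multiple of $2^{m-1}$. So \eqref{eq:F1} gives
\[
D(F)=\eps/2\quad\text{in }\Q/\Zt .
\]
On the other hand,
\[
D(q^m-1)=2^dd!\sum_{i\ge d}\binom mi2^{i-d}S(i,d).
\]
In this sum the term with $i=d$ is $\binom{m}{m/2}\equiv2\pmod4$. The term with $i=d+1$ is divisible by $4$ because $\binom m{d+1}$ is even. The later terms are divisible by $4$ as well. So $D(q^m-1)$ is an odd multiple of $2^m$. Since $d\ge2$, $D$ kills the last term of \eqref{eq:F2}. We conclude that $2^m\tau=\eps/2$, that is,
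\[
\tau\equiv\eps\,2^{-m-1}\pmod{2^{-m}\Zt}.
\]
Multiplying by $5^m-1$ gives $F(5)\equiv\eps\,2^{j+1-m}$ mod $2^{j+2-m}\Zt$.

Replacing $z$ by $z_0$ changes $F(5)$ by a multiple of $(5^m-1)/2^m$, which does not affect this congruence. By naturality, $\psi^5T(z_0)-T(z_0)$ maps to $e(y)$ in $K_{N+1}(Y)$. This proves Proposition \ref{prop:e}.
\end{proof}

The proof of Theorem \ref{thm:image} is now complete.

\section{Proofs of Proposition \ref{prop:cell} and Corollary \ref{cor}}\label{se:last}

We keep the names $\varphi$ and $g$ for the images of these elements in other stunted projective spaces. We use the facts
\[
\pi_{12}^S=\pi_{13}^S=0,\qquad \nu\sigma=0,\qquad \pi_{10}^S=\Z/2(\eta\mu),\qquad \eta^2\mu=4\zeta .
\]

\begin{proof}[Proof of Proposition \ref{prop:cell}]
The integral homology of $P_{N-9}$ is $\Z/2$ in each odd degree from $N-9$ on, and is zero otherwise. By the Atiyah--Hirzebruch spectral sequence, $\pi_{N-7}^S(P_{N-9})$ has order at most $8$. So in $P_{N-10}$ the element $8\varphi$ is a multiple of $\nu$ on the bottom cell. Composing with $\sigma$, we get
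\begin{equation}\label{eq:8g}
8g=0\quad\text{in }\pi_N^S(P_{N-10}).
\end{equation}
For $j=5$ this shows that $2^{j-2}g$ is zero in $P_k$. For $j=6$ we already have $2^{j-2}g=16g=0$ in $Y$.

Next we show that $2^{j-3}g$ is non-zero in $P_k$. Let $a\in\pi_N^S(P^N)$ be the attaching map of the $(N+1)$-cell. It is zero in $P$, so $\eps(a)=0$. By Theorem \ref{thm:image} its image in $Y$ is a multiple of $2^{j-2}g$. The kernel of $\pi_N^S(Y)\to\pi_N^S(P_k)$ is generated by this element and by the image of $\pi_N^S(P^{k-1}_{N-13})$. There are two cases.
\begin{enumerate}
\item Let $j=6$. Then $16g=0$, and $\pi_{126}^S(P^{114}_{113})=0$ because $\pi_{12}^S=\pi_{13}^S=0$. So the kernel is zero, and $8g$ is non-zero in $P_{115}$.
\item Let $j=5$. We have $P^{52}_{50}=(S^{50}\vee S^{51})\cup_{(\eta,2)}e^{52}$. Since $\eta\cdot\eta\mu\ne0$, it follows that $\pi_{62}^S(P^{52}_{50})=\pi_{11}^S/2=\Z/2$. Since $\pi_{13}^S=0$, the group $\pi_{62}^S(P^{52}_{49})$ has order at most $2$. Also $8g$ has order $2$. So the kernel is killed by $2$. It cannot contain $4g$, which has order $4$.
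\end{enumerate}

It remains to identify this non-zero element.

For $j=6$, \eqref{eq:8g} says that $8g$ is zero in $P_{116}$. So in $P_{115}$ it is a multiple of $\zeta$ on the bottom cell. The $116$-cell is attached by a map of degree $2$, so the even multiples of $\zeta$ give zero. Hence $8g$ is $\zeta$ on the bottom cell.

For $j=5$, the group $\pi_{55}^S(P_{54})$ has order at most $4$, again by the Atiyah--Hirzebruch spectral sequence. So in $P_{53}$ the element $4\varphi$ is either zero or $\eta^2$ on the bottom cell. It is not zero, since $4g\ne0$. Hence $4g$ is $\eta^2\sigma$ on the bottom cell.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $k$ is odd, $2[\iota_k,\iota_k]=0$. So (1) and (2) are $2$-local questions. By the EHP sequence, an element $\gamma\in\pi_N(S^k)=\pi^S_{N-k}$ satisfies $[\iota_k,\gamma]=0$ exactly when it is the Hopf invariant of an element of $\pi_{N+k+1}(S^{k+1})$. As $\theta_5$ and $\theta_6$ exist (\cite{BJM84,LWX}), Theorems \ref{thm:six} and \ref{thm:five} give the two vanishing statements. This proves (1).

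The group $\pi_9^S=(\Z/2)^3$ has basis $\eta^2\sigma$, $\nu^3$, $\mu$. To finish (2) we include the routine check on the other two generators. Let $x$ generate $H^1(P;\Z/2)$.

If $\mu$ were a Hopf invariant on $S^{54}$, then by \eqref{eq:EHP} it would lift from the top cell of $P^{53}_{51}$. Since $Sq^2x^{51}\ne0$, the obstruction to such a lift is $\eta\mu$ on the bottom cell of the Moore spectrum $P^{52}_{51}$. This is non-zero, so $[\iota_{53},\mu]\ne0$.

The attaching map of the $57$-cell of $P_{53}$ factors through $P^{55}_{53}\simeq P^{54}_{53}\vee S^{55}$. The group $\pi^S_{56}$ of this wedge is generated by $\nu$ on the bottom cell and by multiples of $\eta$. Since $Sq^4x^{53}\ne0$, the attaching map is $\nu$ on the bottom cell plus a multiple of $\eta$. Composing with $\nu^2$ shows that $\nu^3$ on the bottom cell is zero in $P_{53}$. By Proposition \ref{prop:JH}~(2) with $\alpha=0$, $\nu^3$ is a Hopf invariant. So $[\iota_{53},\nu^3]=0$, and (2) is proved.

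Finally, the Pontryagin--Thom construction identifies the bordism classes of closed framed $126$-dimensional submanifolds of $\R^d$ with $\pi_d(S^{d-126})$. So (3) follows from Theorem \ref{thm:six} and the existence of $\theta_6$.
\end{proof}

\end{document}
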